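\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fso{\mathfrak{so}}
\newcommand\Ui{U^\imath}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\half{\tfrac{1}{2}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

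\title[Modules over split iquantum groups]{Finite-dimensional modules over split iquantum groups of type $ADE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-dimensional modules over the split iquantum groups of simply laced finite type and rank at least two, for every $q \in \C^\times$ that is not a root of unity. All such modules are semisimple. The simple ones form a classical series, which deforms the simple modules of the symmetric subalgebra, and a nonclassical series, which is obtained from the classical series at $-q$ by removing a spin factor. This extends the theorem of Iorgov and Klimyk from type $A$ to types $D$ and $E$. The proof is uniform and uses no quantum Cartan subalgebra.
\end{abstract}

\subjclass[2020]{17B37, 17B10}
\keywords{Quantum symmetric pair, iquantum group, Clifford algebra, spin module, nonclassical module, complete reducibility}

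\maketitle

\section{Introduction}

Let $\fg$ be a complex simple Lie algebra, and suppose that $q \in \C^\times$ is not a root of unity. Then the finite-dimensional $U_q(\fg)$-modules are semisimple, and the simple ones are, up to signs, deformations of the simple $\fg$-modules \cite{Lus88,Ros88,APW91}. If $\fk \subseteq \fg$ is the fixed subalgebra of an involution, the quantum counterpart of $U(\fk)$ is a coideal subalgebra
\[
    \Ui_q \subseteq U_q(\fg),
\]
called an \emph{iquantum group} \cite{Let99,Kol14}. Finding its finite-dimensional modules is a long-standing problem; see \cite{Let19,Wat21,KS24}. The usual methods meet three obstacles. A Cartan subalgebra of $\fk$ is hard to quantize, two $\Ui_q$-modules cannot be tensored together, and some modules have no limit at $q=1$.

The problem has been solved for a few families. For the split pair $(\mathfrak{sl}_n,\fso_n)$, the iquantum group is the algebra $U_q'(\fso_n)$ of \cite{GK91}. Iorgov and Klimyk \cite{IK05} classified its simple modules and proved complete reducibility, using Gelfand--Tsetlin bases. Wenzl \cite{Wen20a} later gave an approach through Verma modules. The pair $(\mathfrak{gl}_{2n},\mathfrak{sp}_{2n})$ was treated by Molev \cite{Mol06}, and $(\fso_{2n},\fso_{2n-1})$ by Kolb and Stephens \cite{KS24}. Watanabe \cite{Wat21} developed a highest-weight theory for classical weight modules in types AI, AII, and AIII; see also \cite{Wan26} for recent diagrammatic work in type $A$. For general pairs with suitable parameters, restrictions of $U_q(\fg)$-modules are semisimple when $q$ is an indeterminate \cite{Let00}, and the iquantum group is isomorphic to $U(\fk)[[h]]$ when $q=e^h$ is formal \cite{DNTY23}. Neither fact determines all the modules. To our knowledge, no classification was available for the split pairs of types $D$ and $E$, even for transcendental $q$.

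In this paper we solve the problem for every split pair of simply laced type and rank $r \ge 2$. We show that all finite-dimensional $\Ui_q$-modules are semisimple, and we construct a bijection
\begin{equation} \label{introbij}
    \Irr(\Ui_q) \longleftrightarrow \Irr(\fk) \sqcup \big( \{\pm 1\}^r \times \Irr_S(\fk) \big).
\end{equation}
(See Theorems~\ref{classical} and~\ref{main}.) Here $S$ is a fixed simple module over a Clifford algebra attached to the Dynkin diagram, and $\Irr_S(\fk)$ consists of the spinorial simple $\fk$-modules that are $S$-isotypic over this algebra. The module corresponding to $L \in \Irr(\fk)$ has dimension $\dim L$, and its tensor products with $U_q(\fg)$-modules decompose as they do at $q=1$. The module corresponding to $(\varepsilon,L)$ has dimension $\dim L / \dim S$.

Our strategy comes from the quantum spin Brauer category of McNamara and Savage \cite{MS25}. They reach the modules missed by the Kauffman category by adjoining one spin object, subject to a Clifford relation. This relation makes certain operators, the \emph{barbells}, satisfy the relations of the iquantum group of type $A$ with $q$ replaced by $-q$. We use the same two ingredients for an arbitrary simply laced diagram. We adjoin a spin module $S$ to the restrictions of $U_q(\fg)$-modules $V$, and we show that every classical simple module is a quotient of some $V$ or $S \otimes V$ (Proposition~\ref{generate}). Removing the Clifford generators from a spinorial module leaves operators with the relations and eigenvalues of barbells, and these account for all nonclassical modules (Proposition~\ref{twist}).

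The remaining difficulty is to prove semisimplicity at each individual value of $q$. We first use the full twist of a braid group action to show that $S$ and the trivial module are projective (Proposition~\ref{minproj}). We then spread this property to all classical simple modules, by a variant of Jantzen's translation principle \cite{Jan79}. Translation out of a wall produces two summands with the same Casimir eigenvalue, and we separate them by a sign carried by the half twist (Lemma~\ref{offwall}).

Several of the ingredients have appeared before. At $q=1$, the module $S$ is a generalized spin representation in the sense of \cite{HKL15}, and spinorial modules were written as products with $S$ in \cite{KN13}. In type $A$, the passage between $q$ and $-q$ occurs in \cite{Wen20b}. Braid symmetries of iquantum groups are constructed in \cite{KP11}, and their action on modules is studied in \cite{WZ25,BER26}. Computing a full twist from its determinant is an argument of Springer for Hecke algebras; see \cite[Th.~9.2.2]{GP00}. Presentations of simple $U_q(\fg)$-modules over $\Ui_q$ appear in \cite{Wat24}. From the existing classification results we use only the case of $U_q'(\fso_3)$. We do not treat pairs that are not split or not simply laced; see Remark~\ref{BC}.

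\section{The iquantum group} \label{sec:iquantum}

This section fixes notation and separates modules into three families. Throughout the paper, $I$ is the vertex set of a Dynkin diagram of type $A_r$ $(r \ge 2)$, $D_r$ $(r \ge 4)$, or $E_r$ $(r=6,7,8)$. We write $i \sim j$ when $i$ and $j$ are adjacent.

\subsection{Definition and classical limit}

\begin{defin}
Let $q$ be a unit of a commutative $\C$-algebra $R$. The \emph{split iquantum group} $\Ui_q$ is the $R$-algebra with generators $B_i$, $i \in I$, and relations
\begin{equation} \label{serre}
    \begin{aligned}
        B_iB_j &= B_jB_i && \text{if } i \not\sim j, \\
        B_i^2B_j - (q+q^{-1})B_iB_jB_i + B_jB_i^2 &= B_j && \text{if } i \sim j.
    \end{aligned}
\end{equation}
\end{defin}

Let $\fg$ be the simple Lie algebra of the diagram, with Chevalley generators $e_i,f_i$, Cartan subalgebra $\fh$, and Weyl group $W$. Let $N$ be its number of positive roots. We normalize the invariant form by $(e_i,f_i)=1$, so that roots have squared length $2$. Let $\theta$ be the involution of $\fg$ that exchanges $e_i$ and $f_i$, and put $\fk = \fg^\theta$. By \cite{Ber89}, after rescaling the generators used there, $B_i \mapsto e_i+f_i$ identifies $\Ui_1$ with $U(\fk)$. The Lie algebra $\fk$ is semisimple. It is listed below, together with the dimension of the spin modules of Section~\ref{sec:spin}.
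\begin{equation} \label{table}
    \begin{array}{c|ccccc}
        \fg & A_r & D_r & E_6 & E_7 & E_8 \\ \hline
        \fk & \fso_{r+1} & \fso_r \oplus \fso_r & \mathfrak{sp}_8 & \mathfrak{sl}_8 & \fso_{16} \\
        \dim S & 2^{\lfloor r/2 \rfloor} & 2^{\lfloor (r-1)/2 \rfloor} & 8 & 8 & 16
    \end{array}
\end{equation}

Fix a Cartan subalgebra $\ft$ of $\fk$ and an open dominant chamber $C_\fk$. Let $\Lambda$ be the weight lattice of $\fk$, let $\rho_\fk$ be its Weyl vector, and put $\Xi = \Lambda \cap C_\fk$. For $\xi \in \Xi$, we denote by $L(\xi)$ the simple $\fk$-module of highest weight $\xi-\rho_\fk$.

\subsection{Coefficients}

Choose a positive multiple $D$ of $8$ such that $D|\xi|^2 \in \Z$ for all $\xi \in \Lambda$. We write $q=u^D$, and $q^x = u^{Dx}$ for $x \in \frac{1}{D}\Z$. Fix $u_0 \in \C^\times$ that is not a root of unity, and let
\[
    A = \{ f \in \C(u) : f \text{ is regular at } 1 \text{ and at } u_0 \}.
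\]
This is a principal ideal domain. Our \emph{coefficient rings} are $A$, its fraction field, its completion $\hat{A} = \C[[u-1]]$, and its residue fields at $u=1$ and $u=u_0$. Unless we say otherwise, modules are free of finite rank and the coefficient ring is $\C$ with $u=u_0$. The words \emph{projective} and \emph{injective} refer to the category of finite-dimensional modules.

For $m \in \half\Z$, put
\[
    b(x) = \frac{x-x^{-1}}{q-q^{-1}}, \qquad [m] = b(q^m), \qquad [m]_+ = b(\sqrt{-1}\, q^m).
\]
Then $[m] \in A$, with value $m$ at $u=1$, and $[-m]_+ = [m]_+$. Note that $b(x)=b(y)$ if and only if $x=y$ or $xy=-1$. It follows that $[m]-[m']$ is a unit of $A$ for $m \ne m'$. It also follows that, at $u=u_0$, the numbers $[m]$, $m \in \half\Z$, and $\pm[m]_+$, $m \in \half+\N$, are pairwise distinct.

\begin{defin}
For a $\Ui_q$-module $M$ over a coefficient ring, let $M_{i,m} = \ker(B_i-[m])$. We call $M$ \emph{classical} if $M = \bigoplus_{m \in \frac{1}{2}\Z} M_{i,m}$ for every $i$. A classical module is \emph{integral} if only $m \in \Z$ occur, and \emph{spinorial} if only $m \in \half+\Z$ occur. At $u=u_0$, we call $M$ \emph{nonclassical} if every $B_i$ is diagonalizable with eigenvalues among the $\pm[m]_+$, $m \in \half+\N$.
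\end{defin}

We have $b(qx)+b(q^{-1}x) = (q+q^{-1})b(x)$ and $b(qx)b(q^{-1}x) = b(x)^2-1$. Thus, for $i \sim j$, relation \eqref{serre} gives
\begin{equation} \label{shift}
    B_iv = b(x)v \implies \big(B_i-b(qx)\big)\big(B_i-b(q^{-1}x)\big)B_jv = 0.
\end{equation}
In the same way, a classical module over any coefficient ring satisfies
\begin{equation} \label{step}
    B_jM_{i,m} \subseteq M_{i,m+1} \oplus M_{i,m-1}, \qquad i \sim j.
\end{equation}

\subsection{The three families}

We need the following result on $U_q'(\fso_3)$. The generators in the references differ from ours by a factor of $\sqrt{-1}$.

\begin{theo}[\cite{HKP99,IK05}] \label{ranktwo}
In type $A_2$, every finite-dimensional $\Ui_q$-module is semisimple. On a simple module of dimension $d$, the eigenvalues of $B_1$ are either
\[
    [m],\quad m = \tfrac{1-d}{2}, \tfrac{3-d}{2}, \dotsc, \tfrac{d-1}{2},
    \qquad \text{or} \qquad
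    \varepsilon[m]_+,\quad m = \half, \tfrac{3}{2}, \dotsc, d-\half,
\]
for a fixed sign $\varepsilon$.
\end{theo}

\begin{prop} \label{families}
Every $\Ui_q$-module is uniquely the direct sum of an integral, a spinorial, and a nonclassical submodule. The same holds at $u=1$, without the third summand.
\end{prop}

\begin{proof}
First consider a simple module in type $A_2$. By symmetry, Theorem~\ref{ranktwo} also applies to $B_2$. If $B_1$ has the first spectrum, then $\tr B_2=0$ by \eqref{step}. The sum of the second spectrum is a nonzero multiple of $q^d-q^{-d}$, so $B_2$ has the first spectrum too. Exchanging the two generators, we see that their eigenvalues always belong to the same family.

Now let $M$ be a module in any type. Restricting to the edges of the diagram shows that each $B_i$ is diagonalizable, and that the sum of its eigenspaces in a given family is the same for adjacent vertices. Since the diagram is connected, this subspace is independent of $i$. Hence it is a submodule. At $u=1$, use the representation theory of $\fso_3$ in place of Theorem~\ref{ranktwo}.
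\end{proof}

\subsection{Tensor products}

Let $E_i,F_i,K_i^{\pm1}$ be the generators of $U_q(\fg)$, with
\[
    \Delta(E_i) = E_i \otimes 1 + K_i \otimes E_i, \quad
    \Delta(F_i) = F_i \otimes K_i^{-1} + 1 \otimes F_i, \quad
    \Delta(K_i) = K_i \otimes K_i.
\]
For a dominant weight $\lambda = (\lambda_i)_{i \in I}$, let $V(\lambda)$ be the type-$1$ Weyl module. It is defined over $A$, and hence over every coefficient ring. At $u=1$ it is the simple $\fg$-module, with $K_i=1$. Over each coefficient field it is simple, and it is presented by a generator $v_\lambda$, the quantum Serre relations among the $F_i$, and the relations $F_i^{\lambda_i+1}v_\lambda=0$ \cite{Lus88,Ros88,APW91}.

If $M$ is a $\Ui_q$-module and $V$ is a type-$1$ module over $U_q(\fg)$, then $M \otimes V$ is a $\Ui_q$-module, with $B_i$ acting by
\begin{equation} \label{coaction}
    B_i \otimes K_i^{-1} + 1 \otimes \big( F_i + q^{-1}E_iK_i^{-1} \big).
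\end{equation}
This is the coideal property \cite{Let99,Kol14}; the relations \eqref{serre} can also be checked by expansion. Taking $M$ to be the trivial module, on which all $B_i$ vanish, gives the restriction of $V$. At $u=1$ we obtain the usual tensor product of $\fk$-modules.

This product is associative in $V$, and the left and right duals of $V$ are isomorphic. So we have natural isomorphisms
\begin{equation} \label{adjoint}
    \begin{aligned}
        \Hom(M \otimes V, M') &\cong \Hom(M, M' \otimes V^*), \\
        \Hom(M', M \otimes V) &\cong \Hom(M' \otimes V^*, M).
    \end{aligned}
\end{equation}
In particular, $- \otimes V$ preserves projective modules and injective modules.

\begin{lem} \label{rankone}
Work over a coefficient field. Let $0 \ne s \in M_{i,a}$, and let $V_n \subseteq V$ be a simple submodule of dimension $n+1$ for $E_i,F_i,K_i^{\pm1}$. Then $B_i$ preserves $s \otimes V_n$, where its characteristic polynomial is
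\[
    p_{a,n}(z) = \prod_{k=0}^n \big( z-[a+n-2k] \big).
\]
Consequently, over any coefficient ring, $M \otimes V(\lambda)$ is classical whenever $M$ is.
\end{lem}

\begin{proof}
The operator on $s \otimes V_n$ depends only on $a$ and $n$. The case $n=0$ is clear. For $n=1$, it has trace $(q+q^{-1})[a]$ and determinant $[a]^2-1$, so its eigenvalues are $[a \pm 1]$. The general case follows by induction, using $V_n \otimes V_1 \cong V_{n+1} \oplus V_{n-1}$. For the last assertion, pass to the fraction field to see that $B_i$ is killed by a product of distinct factors $z-[m]$, and recall that the differences $[m]-[m']$ are units.
\end{proof}

\section{The spin module} \label{sec:spin}

We now attach a Clifford algebra to the diagram. It reduces the nonclassical modules to spinorial ones, and it provides the modules from which all classical modules are generated.

\subsection{The Clifford algebra}

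Let $\Cl$ be the $\C$-algebra with generators $\gamma_i$, $i \in I$, such that $\gamma_i^2=1$, and such that $\gamma_i$ and $\gamma_j$ anticommute if $i \sim j$ and commute otherwise. It is a twisted group algebra of $(\Z/2\Z)^I$. So it is semisimple, its centre is spanned by monomials, and its simple modules have dimension $2^k$, where $2k$ is the rank of the Cartan matrix modulo $2$. This gives the last row of \eqref{table}.

Let $M$ be integral or spinorial, and put $\delta=0$ or $\delta=\half$ accordingly. Define the \emph{parity operator} $\pi_i$ to act on $M_{i,m}$ by $(-1)^{m-\delta}$.

\begin{lem} \label{parity}
Over any coefficient ring, $\pi_i$ anticommutes with $B_j$ if $i \sim j$, and commutes with it otherwise. If $M$ is integral, then the $\pi_i$ commute. If $M$ is spinorial, then $\gamma_i \mapsto \pi_i$ defines an action of $\Cl$.
\end{lem}

\begin{proof}
The first statement follows from \eqref{serre} and \eqref{step}. It implies that $\pi_i$ maps $M_{j,m}$ to $M_{j,-m}$ if $i \sim j$, and preserves $M_{j,m}$ otherwise. Now note that $(-1)^{m-\delta}$ is an even function of $m$ for $\delta=0$ and an odd function for $\delta=\half$.
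\end{proof}

By Lemma~\ref{parity}, the centre of $\Cl$ commutes with every $B_j$ on a spinorial module. Hence a simple spinorial module, at $u=u_0$ or $u=1$, is isotypic over $\Cl$.

\subsection{Barbell modules}

\begin{defin}
A \emph{barbell module} is a nonclassical module on which all eigenvalues of all $B_i$ are of the form $[m]_+$. For a module $M$ and $\varepsilon \in \{\pm1\}^I$, we write $M^\varepsilon$ for the twist of $M$ by the automorphism $B_i \mapsto \varepsilon_iB_i$.
\end{defin}

Everything we prove about $\Ui_q$ also applies to $\Ui_{-q}$. We choose the $D$-th root of $-q$ so that $(-q)^{1/2} = -\sqrt{-1}\,q^{1/2}$, and we write $[m]'$ for the quantum numbers at $-q$. Then
\begin{equation} \label{plus}
    [m]_+ = (-1)^{m-1/2}[m]', \qquad m \in \half+\Z.
\end{equation}
Up to a common factor, the right-hand sides are the eigenvalues of the barbell for an odd orthogonal quantum group with parameter $-q$; see \cite[\S7]{MS25}. This explains the name.

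\begin{prop} \label{twist}
\begin{enumerate}
    \item[(a)] Every nonclassical module is uniquely of the form $\bigoplus_{\varepsilon \in \{\pm1\}^I} (P_\varepsilon)^\varepsilon$, where the $P_\varepsilon$ are barbell modules.
    \item[(b)] The category of barbell $\Ui_q$-modules equipped with a commuting action of $\Cl$ is isomorphic to the category of spinorial $\Ui_{-q}$-modules. The generators of $\Ui_{-q}$ act by $B_i' = B_i\gamma_i$, with parity operators $\gamma_i$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix $i$ and a sign $\varepsilon_i$. By \eqref{shift} and the equality $[-\half]_+ = [\half]_+$, the sum of the eigenspaces of $B_i$ with eigenvalues $\varepsilon_i[m]_+$ is a submodule. The corresponding projections are module endomorphisms and are polynomials in the $B_i$. So they commute, and their joint decomposition is the required one.

(b) Suppose that operators $B_i$ commute with an action of $\Cl$, and put $B_i'=B_i\gamma_i$. For $i \sim j$ we have $\gamma_i\gamma_j\gamma_i=-\gamma_j$, and so
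\begin{multline*}
    (B_i')^2B_j' + (q+q^{-1})B_i'B_j'B_i' + B_j'(B_i')^2 - B_j' \\
    = \big( B_i^2B_j - (q+q^{-1})B_iB_jB_i + B_jB_i^2 - B_j \big)\gamma_j.
\end{multline*}
Thus the $B_i$ satisfy \eqref{serre} at $q$ if and only if the $B_i'$ satisfy it at $-q$.

In a barbell module, the eigenvalues of $(B_i,\gamma_i)$ on a joint eigenspace can be written uniquely as $([m]_+, (-1)^{m-1/2})$ with $m \in \half+\Z$. By \eqref{plus}, $B_i'$ acts there by $[m]'$. Hence we obtain a spinorial module with parity operators $\gamma_i$. Conversely, given a spinorial $\Ui_{-q}$-module, put $\gamma_i=\pi_i$ and $B_i=B_i'\pi_i$. The $B_i$ commute with the $\gamma_j$ by Lemma~\ref{parity}, and they have eigenvalues $[m]_+$ by \eqref{plus}. The two constructions are mutually inverse.
\end{proof}

\subsection{Generation of classical modules}

We have $[\half]^2(2+q+q^{-1})=1$. So, over any coefficient ring, a $\Cl$-module becomes a spinorial $\Ui_q$-module if we let $B_i$ act by $[\half]\gamma_i$.

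\begin{defin}
A \emph{spin module} is a $\Ui_q$-module obtained in this way from a simple $\Cl$-module. A module is \emph{minimal} if it is the trivial module or a spin module.
\end{defin}

Minimal modules are simple at $u=u_0$ and at $u=1$. The next two results hold at both of these points.

\begin{lem} \label{bound}
Let $Z$ be a $\Ui_q$-module, not assumed to be finite dimensional, that is generated by a finite-dimensional subspace $Z_0$. If $B_i^{\lambda_i+1}Z_0 \subseteq \sum_{k \le \lambda_i} B_i^kZ_0$ for all $i$, then $\dim Z \le \dim Z_0 \cdot \dim V(\lambda)$.
\end{lem}

\begin{proof}
Filter $Z$ by the length of words in the $B_i$ applied to $Z_0$. On the associated graded space, the $B_i$ induce operators of degree one. These satisfy the quantum Serre relations, and their $(\lambda_i+1)$-st powers kill $Z_0$. So the associated graded space is a quotient of $V(\lambda) \otimes Z_0$.
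\end{proof}

\begin{prop} \label{generate}
Every simple classical module is a quotient of $S \otimes V(\lambda)$ for some minimal module $S$ and some dominant weight $\lambda$.
\end{prop}

\begin{proof}
We first present $S \otimes V(\lambda)$. Let $Z$ be the quotient of the free module $\Ui_q \otimes_\C S$ by the submodule generated by
\[
    p_{a,\lambda_i}(B_i) \otimes s, \qquad i \in I,\ a \in \half\Z,\ s \in S_{i,a}.
\]
By Lemma~\ref{rankone}, $1 \otimes s \mapsto s \otimes v_\lambda$ defines a homomorphism $Z \to S \otimes V(\lambda)$. The only term of \eqref{coaction} that lowers the weight in $V(\lambda)$ is $1 \otimes F_i$. So the homomorphism is surjective, by induction on the depth of a weight. By Lemma~\ref{bound}, it is an isomorphism. Thus $\Hom(S \otimes V(\lambda),M)$ is the space of linear maps $f \colon S \to M$ such that
\begin{equation} \label{condition}
    p_{a,\lambda_i}(B_i) f(S_{i,a}) = 0 \qquad \text{for all } i,a.
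\end{equation}

Let $M$ be simple and classical. By Proposition~\ref{families}, it is integral or spinorial. If it is integral, let $S$ be trivial, and let $f(1)$ be a joint eigenvector of the $\pi_i$. Then \eqref{condition} holds if each $\lambda_i$ is large and $(-1)^{\lambda_i}$ is the eigenvalue of $\pi_i$. If $M$ is spinorial, let $f$ be the inclusion of a simple $\Cl$-submodule $S$, regarded as a spin module. Then $f(S_{i,a}) \subseteq \bigoplus_{m \in a+2\Z} M_{i,m}$, and so \eqref{condition} holds if each $\lambda_i$ is large and even. In both cases we obtain a nonzero homomorphism to $M$.
\end{proof}

\section{The full twist} \label{sec:twist}

In this section we construct a substitute for the Casimir element, and we use it to show that minimal modules are projective. Let $M$ be a classical module over any coefficient ring. Define $T_i$ to act on $M_{i,m}$ by
\[
    \tau(m) = e^{\pi\sqrt{-1}\,m/2}\, q^{m^2/2}.
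\]
These operators commute with all homomorphisms of classical modules. At $u=1$ we have $T_i = \exp(\pi\sqrt{-1}\,B_i/2)$. In the adjoint representation, this is an automorphism of $\fg$ that preserves $\fk$ and acts on $\fh$ by the simple reflection $s_i$.

\begin{lem} \label{braid}
If $i \sim j$, then $T_iT_jB_i = B_jT_iT_j$. The $T_i$ satisfy the braid relations.
\end{lem}

\begin{proof}
We have $\tau(m \pm 1)/\tau(m) = \pm\sqrt{-1}\,q^{1/2 \pm m}$, and
\begin{align*}
    q^{1/2}[m \pm 1] - q^{-1/2}[m] &= \pm q^{1/2 \pm m}, \\
    q^{1/2}[m] - q^{-1/2}[m \pm 1] &= \mp q^{-1/2 \mp m}.
\end{align*}
Comparing the two components in \eqref{step}, we obtain
\begin{align*}
    T_iB_jT_i^{-1} &= \sqrt{-1}\,\big( q^{1/2}B_iB_j - q^{-1/2}B_jB_i \big), \\
    T_i^{-1}B_jT_i &= \sqrt{-1}\,\big( q^{1/2}B_jB_i - q^{-1/2}B_iB_j \big).
\end{align*}
Hence $T_i^{-1}B_jT_i = T_jB_iT_j^{-1}$, which is the first claim. It follows that $T_iT_j$ maps $M_{i,m}$ to $M_{j,m}$, and so $T_iT_jT_i=T_jT_iT_j$. For $i \not\sim j$, the operators $T_i$ and $T_j$ commute because $B_i$ and $B_j$ do.
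\end{proof}

We can therefore define $T_w$, $w \in W$, using reduced expressions. Let $w_0$ be the longest element, and define $i^*$ by $\alpha_{i^*} = -w_0\alpha_i$, where the $\alpha_i$ are the simple roots. The \emph{half twist} and the \emph{full twist} of $M$ are
\[
    T_M = T_{w_0}, \qquad \Theta_M = T_{w_0}^2.
\]

\begin{prop} \label{central}
We have $T_MB_i = B_{i^*}T_M$, and so $\Theta_M$ is a module automorphism. Moreover, for any $i \in I$, there is a root of unity $\zeta$ such that
\begin{equation} \label{det}
    \det \Theta_M = \zeta\, q^{N c(M)}, \qquad \text{where } c(M) = \sum_m m^2 \rk M_{i,m}.
\end{equation}
\end{prop}

\begin{proof}
We claim that $T_wB_i=B_jT_w$ whenever $w\alpha_i=\alpha_j$, and we use the usual induction on the length of $w$. If $w \ne 1$, choose $k$ with $w\alpha_k<0$. Write $w=w'y$, where $1 \ne y \in \langle s_i,s_k \rangle$ and $w'\alpha_i, w'\alpha_k>0$. Then $T_w=T_{w'}T_y$. Since $w'y\alpha_i$ is simple, so is $y\alpha_i$. Thus either $i \not\sim k$ and $y=s_k$, or $i \sim k$ and $y=s_is_k$. The claim holds for $y$ by \eqref{serre} or Lemma~\ref{braid}, and for $w'$ by induction. Taking $w=w_0s_i$ gives the first assertion.

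By Lemma~\ref{braid}, $\rk M_{i,m}$ does not depend on $i$. Since $\Theta_M$ is a product of $2N$ of the operators $T_j$, formula \eqref{det} follows.
\end{proof}

\begin{prop} \label{minproj}
At $u=u_0$, minimal modules are projective and injective.
\end{prop}

\begin{proof}
Let $S$ be minimal, and put $\delta=0$ if $S$ is trivial and $\delta=\half$ otherwise. It suffices to show that every extension $Z$ between $S$ and a simple module $M$, in either order, splits. By Proposition~\ref{families}, we may assume that $M$ and $Z$ belong to the same family as $S$. The full twist acts on $S$ and $M$ by scalars. If these are different, then the eigenspaces of $\Theta_Z$ split the extension.

Suppose that the scalars are equal. Since $u_0$ is not a root of unity, \eqref{det} gives
\[
    \frac{c(M)}{\dim M} = \frac{c(S)}{\dim S} = \delta^2.
\]
But $m^2 \ge \delta^2$ for all $m \in \delta+\Z$. Hence only $m=\pm\delta$ occur in $M$, and therefore in $Z$. If $\delta=0$, then every $B_i$ vanishes on $Z$. If $\delta=\half$, then $B_i=[\half]\pi_i$ on $Z$, so the action factors through $\Cl$. In both cases $Z$ is semisimple.
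\end{proof}

\section{Models} \label{sec:models}

We next compare the points $u=1$ and $u=u_0$.

\begin{defin}
A \emph{model} is a classical $\Ui_q$-module $X$ over $A$. We write $X|_1$ and $X|_q$ for its specializations at $u=1$ and $u=u_0$.
\end{defin}

Submodules of models are models, since the projections onto the $X_{i,m}$ are polynomials in $B_i$ over $A$. By Lemma~\ref{rankone}, $X \otimes V(\lambda)$ is a model whenever $X$ is.

\begin{lem} \label{rigid}
Let $X$ and $Y$ be models. Then $\Hom(X,Y)|_1 = \Hom_\fk(X|_1,Y|_1)$. If $X|_q$ is projective, then
\[
    \dim \Hom(X|_q,Y|_q) = \dim \Hom_\fk(X|_1,Y|_1).
\]
\end{lem}

\begin{proof}
For a $\Ui_q$-bimodule $G$, let $H^0(G)$ be the set of elements commuting with all $B_i$, and let $H^1(G)$ be the module of $A$-linear derivations $\Ui_q \to G$ modulo inner ones. Take $G=\Hom_A(X,Y)$, and let $t$ be $u-1$ or $u-u_0$. The snake lemma gives an exact sequence
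\[
    0 \to H^0(G)/tH^0(G) \to H^0(G/tG) \to H^1(G) \xrightarrow{\ t\ } H^1(G) \to H^1(G/tG).
\]
The last term is $\Ext^1$ between the specializations of $X$ and $Y$. It vanishes at $u=1$ because $\fk$ is semisimple, and it vanishes at $u=u_0$ if $X|_q$ is projective. In either case, $t$ is a surjective endomorphism of the finitely generated $A$-module $H^1(G)$, and hence it is injective. So the free $A$-module $H^0(G)=\Hom(X,Y)$ specializes to the full space of homomorphisms at that point.
\end{proof}

For a $\fk$-module $M$ and $n \in \Q$, let $M[n]$ be the sum of the submodules isomorphic to some $L(\xi)$ with $|\xi|^2=n$. A scalar has \emph{level} $n$ if it is a root of unity times $q^{2(n-|\rho_\fk|^2)}$. Scalars of different levels remain different at $u=u_0$.

\begin{lem} \label{level}
Let $Y$ be a model.
\begin{enumerate}
    \item[(a)] The module $Y \otimes_A \hat{A}$ is a direct sum of modules $Z$ with $Z|_1$ simple and $\End(Z)=\hat{A}$. There are no nonzero homomorphisms between summands with nonisomorphic specializations. If $Z|_1 \cong L(\xi)$, then $\Theta_Z$ is a scalar of level $|\xi|^2$.
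    \item[(b)] For each $n$, there is a submodule $Y[n] \subseteq Y$, stable under $\End(Y)$, such that $Y[n]|_1 = (Y|_1)[n]$, and such that $Y[n]|_q$ is the sum of the generalized eigenspaces of $\Theta$ on $Y|_q$ with eigenvalues of level $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma~\ref{rigid}, the finite free $\hat{A}$-algebra $\End(Y \otimes \hat{A})$ specializes to $\End_\fk(Y|_1)$. Lifting a complete set of primitive orthogonal idempotents gives the first two statements.

Conjugating the $B_i$ by the $T_w$ at $u=1$ gives an orthogonal basis of $\fk$, consisting of one element $B_\alpha \in \fg_\alpha \oplus \fg_{-\alpha}$ for each positive root $\alpha$. We have $(B_\alpha,B_\alpha)=2$, and all the $B_\alpha^2$ have trace $c(L(\xi))$ on $L(\xi)$. The Casimir element $\half\sum_\alpha B_\alpha^2$ acts on $L(\xi)$ by $|\xi|^2-|\rho_\fk|^2$. Taking traces, we find
\[
    N c(Z) = N c(L(\xi)) = 2\big( |\xi|^2-|\rho_\fk|^2 \big) \rk Z.
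\]
Since $\Theta_Z$ is a scalar, the last statement now follows from \eqref{det}.

(b) By (a), $\Theta_Y$ is killed by a product of distinct factors $z-\vartheta$, where each $\vartheta \in A$ has some level. Let $Y[n]$ be the kernel of the product of the factors of level $n$. Then $Y[n] \otimes \hat{A}$ is the sum of the summands $Z$ of level $n$, which gives the description at $u=1$. After localizing at $u_0$, the difference of two scalars of different levels is a unit. So $Y$ becomes the direct sum of the $Y[n]$ there, which gives the description at $u=u_0$.
\end{proof}

\begin{defin}
A weight $\xi \in \Xi$ is \emph{good} if there is a model $X$ such that $X|_1 \cong L(\xi)$ and $X|_q$ is simple, projective, and injective. We then call $X$ a \emph{good model} of $\xi$.
\end{defin}

By Proposition~\ref{minproj}, the minimal modules over $A$ are good models. The following result produces further ones.

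\begin{prop} \label{propagate}
Let $X$ be a good model, let $V=V(\lambda)$, and let $Y=(X \otimes V)[n]$. Suppose that $Y$ is a direct sum of models $Y^1,\dotsc,Y^k$ whose specializations at $u=1$ are simple and pairwise nonisomorphic. Then each $Y^a$ is a good model. In particular, if $\xi$ is good and $(L(\xi) \otimes V)[n] \cong L(\xi')$, then $\xi'$ is good.
\end{prop}

\begin{proof}
The module $Y^a|_q$ is a direct summand of $X|_q \otimes V$, so it is projective and injective. Let $M$ be a simple quotient of it. Since $X|_q$ is simple, projective, and injective, \eqref{adjoint} shows that both
\[
    \dim \Hom(X|_q \otimes V, M) \qquad \text{and} \qquad \dim \Hom(M, X|_q \otimes V)
\]
equal the multiplicity of $X|_q$ as a composition factor of $M \otimes V^*$. The first is nonzero, and so $M$ embeds in $X|_q \otimes V$. Since $\Theta_M$ has level $n$, the image lies in $Y|_q$.

We thus have a nonzero composite $Y^a|_q \to M \to Y|_q$. By Lemma~\ref{rigid}, the space $\Hom(Y^a|_q,Y|_q)$ is spanned by the inclusion. Hence the composite is injective, and $Y^a|_q \cong M$ is simple.
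\end{proof}

\section{Translation} \label{sec:translation}

The aim of this section is to prove that every element of $\Xi$ is good.

\subsection{Chambers}

The centralizer $\fh'$ of $\ft$ in $\fg$ is a $\theta$-stable Cartan subalgebra \cite[Prop.~6.60]{Kna02}. In this section, roots and weights of $\fg$ are taken with respect to $\fh'$. Let $\mathcal{E}$ be the real span of the roots, and let $P \subseteq \mathcal{E}$ be the weight lattice. We identify the real span of $\Lambda$ with $\mathcal{E}^\theta$, so that restriction to $\ft$ is the orthogonal projection $\eta \mapsto \eta_\ft = \half(\eta+\theta\eta)$. Let $P_\ft \subseteq \Lambda$ be the image of $P$. No root restricts to zero.

A root $\beta$ is \emph{noncompact} if $\theta\beta=\beta$ and $\theta$ acts on $\fg_\beta$ by $-1$. If $\beta$ is any other root, then $\beta_\ft$ is a root of $\fk$, since $x+\theta x \ne 0$ for $0 \ne x \in \fg_\beta$. Every root of $\fk$ arises in this way.

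A \emph{chamber} is a connected component of the complement in $\mathcal{E}^\theta$ of the root hyperplanes of $\fg$. Each chamber $C$ is the intersection of $\mathcal{E}^\theta$ with a $\theta$-stable Weyl chamber of $\fg$. So it determines simple roots and fundamental weights, and these are permuted by $\theta$. If $\lambda \in P$ is dominant for $C$, we write $V_C(\lambda)$ for the simple $\fg$-module with this highest weight, and also for the corresponding Weyl module over $A$.

If $\xi \in \Xi \cap \overline{C}$, then $C \subseteq C_\fk$, and so $\xi+\lambda_\ft \in \Xi$ for every $\lambda$ that is dominant for $C$. We will compute tensor products using the Brauer--Klimyk formula. For a $\fk$-module $V$ with $\ft$-weight spaces $V_\nu$, it gives
\begin{equation} \label{BK}
    \operatorname{ch} \big( (L(\xi) \otimes V)[n] \big) = \sum_{|\xi+\nu|^2=n} (\dim V_\nu)\, \chi(\xi+\nu),
\end{equation}
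where $\chi$ is antisymmetric under the Weyl group of $\fk$ and $\chi(\xi') = \operatorname{ch} L(\xi')$ for $\xi' \in \Xi$.

\begin{lem} \label{norms}
Let $\xi \in \overline{C}$, let $\lambda$ be dominant for $C$, and let $\eta$ be a weight of $V_C(\lambda)$.
\begin{enumerate}
    \item[(a)] We have $|\xi+\eta_\ft| \le |\xi+\lambda_\ft|$, and equality implies $(\xi,\lambda-\eta)=0$.
    \item[(b)] We have $|\xi+\lambda_\ft-\eta_\ft| \ge |\xi|$, and equality implies $\eta=\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
The weight $\lambda-\eta$ is a sum of positive roots, so $(\xi,\lambda_\ft-\eta_\ft) = (\xi,\lambda-\eta) \ge 0$. If $\eta \ne \lambda$, then pairing with a point of $C$ shows that $\eta_\ft \ne \lambda_\ft$. This proves (b).

For (a), it remains to show that $|\eta_\ft| \le |\lambda_\ft|$. Choose a chamber $C'$ whose closure contains $\eta_\ft$. The element $w$ of the Weyl group that carries the Weyl chamber of $C$ to that of $C'$ is unique, and hence commutes with $\theta$. Since $w\lambda$ is the highest weight for $C'$, we have
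\[
    |\eta_\ft|^2 = (\eta_\ft,\eta) \le (\eta_\ft,w\lambda) = (\eta_\ft,w\lambda_\ft) \le |\eta_\ft|\,|\lambda_\ft|. \qedhere
\]
\end{proof}

\begin{lem} \label{inside}
If a chamber $C$ contains a good weight $\xi$, then every element of $\Xi \cap \overline{C} \cap (\xi+P_\ft)$ is good.
\end{lem}

\begin{proof}
Let $\xi'$ be such an element. Choose $\lambda$ and $\mu$, dominant for $C$, such that $\xi+\lambda_\ft = \xi'+\mu_\ft$, and call this weight $\xi''$. Since $\xi \in C$, equality holds in Lemma~\ref{norms}(a) only for $\eta=\lambda$. So \eqref{BK} and the two parts of Lemma~\ref{norms} give
\[
    \big( L(\xi) \otimes V_C(\lambda) \big)\big[|\xi''|^2\big] \cong L(\xi''), \qquad
    \big( L(\xi'') \otimes V_C(\mu)^* \big)\big[|\xi'|^2\big] \cong L(\xi').
\]
Now apply Proposition~\ref{propagate} twice.
\end{proof}

\subsection{Walls}

\begin{lem} \label{offwall}
If the closure of a chamber $C$ contains a good weight $\xi$, then $C$ contains a good element of $\xi+P_\ft$.
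\end{lem}

\begin{proof}
Let $J$ be the set of simple roots of $C$ orthogonal to $\xi$. We use induction on $|J|$, the case $J=\varnothing$ being trivial. No root of $\fk$ is orthogonal to $\xi$, so the roots in $J$ are noncompact. They are also pairwise orthogonal. Indeed, if two were adjacent, then $\theta$ would act by $+1$ on the root space of their sum, which would be a root of $\fk$ orthogonal to $\xi$.

Choose $\beta \in J$, let $\lambda$ be the corresponding fundamental weight, and put $V=V_C(\lambda)$. Note that $\theta\lambda=\lambda$. The simple roots orthogonal to $\xi+\lambda$ are those in $J \setminus \{\beta\}$, so it suffices to show that $\xi+\lambda$ is good.

The weights $\eta$ of $V$ with $(\xi,\lambda-\eta)=0$ are those in $\lambda-\N J$. These are $\lambda$ and $s_\beta\lambda=\lambda-\beta$, each of multiplicity one. The reflection $s_\beta$ fixes $\xi$ and preserves $\mathcal{E}^\theta$. So $\xi+\lambda$ and $\xi+\lambda-\beta$ have the same squared length $n$, and they both lie in $\Xi$, since $\xi$ is in the closures of $C$ and $s_\beta C$. Let $X$ be a good model of $\xi$, and put $Y=(X \otimes V)[n]$. By \eqref{BK} and Lemma~\ref{norms}(a),
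\begin{equation} \label{two}
    Y|_1 \cong L(\xi+\lambda) \oplus L(\xi+\lambda-\beta).
\end{equation}
By Proposition~\ref{propagate}, it is enough to lift this decomposition to $Y$.

The twist of the $\fg$-module $V$ by $\theta$ is isomorphic to $V$, since $\theta\lambda=\lambda$. It is also isomorphic to $V^*$, since $\theta$ acts on the original Cartan subalgebra $\fh$ by $-1$. Hence the highest weight of $V$ with respect to $\fh$ is invariant under $i \mapsto i^*$. So there is an involution $\sigma$ of $V$, defined over $A$, that conjugates $E_i,F_i,K_i$ to $E_{i^*},F_{i^*},K_{i^*}$. By Proposition~\ref{central} and \eqref{coaction}, both $T_X \otimes \sigma$ and $T_{X \otimes V}$ conjugate $B_i$ to $B_{i^*}$ on $X \otimes V$. Therefore
\[
    \mathcal{K} = T_{X \otimes V}\,(T_X \otimes \sigma)^{-1}
\]
is a module endomorphism. In particular, it preserves $Y$ and commutes with $T_{X \otimes V}$. Thus its two factors commute, and
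\begin{equation} \label{Ksquare}
    \mathcal{K}^2 = \Theta_{X \otimes V}\,(\Theta_X \otimes 1)^{-1}.
\end{equation}

At $u=1$, we have $T_{X \otimes V} = T_X \otimes T_V$, and so $\mathcal{K} = 1 \otimes \kappa$, where $\kappa=T_V\sigma$. Conjugation by $\kappa$ induces an automorphism of $\fg$ that acts by $-1$ on $\fh$ and fixes each $e_i+f_i$. This automorphism must be $\theta$. Hence $\kappa^2$ is a scalar, and $V=V^+ \oplus V^-$ as a $\fk$-module, where $\kappa$ acts on $V^\pm$ by $\pm c$ for some $c \in \C^\times$. The weight lines $V_\lambda$ and $V_{\lambda-\beta} = \fg_{-\beta}V_\lambda$ are stable under $\kappa$. Their eigenvalues are opposite, because $\beta$ is noncompact. Applying \eqref{BK} to $V^+$ and $V^-$, we see that $\mathcal{K}$ acts on the two summands of \eqref{two} by $c$ and $-c$, in some order.

By Lemma~\ref{level}(a), $Y \otimes \hat{A}$ has two summands, and $\mathcal{K}$ acts on each by a scalar. By \eqref{Ksquare}, both scalars are complex multiples of $q^{n-|\xi|^2}$. Evaluating at $u=1$ shows that they are $\pm c\,q^{n-|\xi|^2}$. Hence $c^{-1}q^{|\xi|^2-n}\mathcal{K}$ is an involution of the model $Y$, and its eigenspaces lift \eqref{two}.
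\end{proof}

\begin{lem} \label{cross}
Let $C,C' \subseteq C_\fk$ be chambers with a common facet. If $C$ contains a good weight $\xi$, then $C'$ contains a good element of $\xi+P_\ft$.
\end{lem}

\begin{proof}
The common facet is orthogonal to a simple root $\beta$ of $C$. Its relative interior lies in $C_\fk$, so $\beta$ is noncompact and $C'=s_\beta C$. By adding integer multiples of restricted fundamental weights to $\xi$, we find $\xi' \in \xi+P_\ft$ such that
\[
    a := (\xi',\beta) \in [0,1), \qquad (\xi',\beta') > 2 \ \text{ for all other simple roots } \beta'.
\]
Then $\xi' \in \Xi \cap \overline{C}$, and $\xi'$ is good by Lemma~\ref{inside}. If $a=0$, then $\xi' \in \overline{C'}$, and we are done by Lemma~\ref{offwall}.

Suppose that $0<a<1$. We have $(\xi',\alpha)>2$ for every positive root $\alpha \ne \beta$, and so $\xi'-\beta \in C'$. For a weight $\eta$ of the adjoint module, consider
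\[
    |\xi'+\eta_\ft|^2-|\xi'|^2 = 2(\xi',\eta)+|\eta_\ft|^2.
\]
For $\eta=-\beta$, this is $2-2a$, which lies in the interval $(0,2)$. It is zero for $\eta=0$, greater than $2$ for positive roots, and negative for the other negative roots. Hence \eqref{BK} gives $(L(\xi') \otimes \fg)[|\xi'-\beta|^2] \cong L(\xi'-\beta)$, and $\xi'-\beta$ is good by Proposition~\ref{propagate}.
\end{proof}

\begin{prop} \label{allgood}
Every $\xi \in \Xi$ is good.
\end{prop}

\begin{proof}
By Proposition~\ref{generate} at $u=1$, the module $L(\xi)$ is a summand of $S \otimes V(\lambda)$ for some minimal module $S=L(\xi_0)$. Hence $\xi \in \xi_0+P_\ft$. The weight $\xi_0$ is good, so, by Lemma~\ref{offwall}, some chamber in $C_\fk$ contains a good element of this coset. Since $C_\fk$ is convex, any two chambers in it are joined by a sequence of adjacent chambers in it. By Lemma~\ref{cross}, every chamber in $C_\fk$ contains a good element of the coset. Now apply Lemma~\ref{inside} to a chamber whose closure contains $\xi$.
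\end{proof}

\section{Classification and complete reducibility} \label{sec:classification}

We can now prove the main results. Recall that $q=u_0^D$ is an arbitrary nonzero complex number that is not a root of unity. For $\xi \in \Xi$, choose a good model $X$ of $\xi$, and put $L_q(\xi)=X|_q$.

\begin{theo} \label{classical}
Every classical $\Ui_q$-module is semisimple, and the $L_q(\xi)$, $\xi \in \Xi$, form a complete set of pairwise nonisomorphic simple classical modules. Furthermore:
\begin{enumerate}
    \item[(a)] The multiplicity of $[m]$ as an eigenvalue of $B_i$ on $L_q(\xi)$ equals that of $m$ on $L(\xi)$. In particular, $\dim L_q(\xi)=\dim L(\xi)$.
    \item[(b)] The multiplicity of $L_q(\xi')$ in $L_q(\xi) \otimes V(\lambda)$ equals that of $L(\xi')$ in $L(\xi) \otimes V(\lambda)$. In particular, restriction from $U_q(\fg)$ to $\Ui_q$ obeys the branching rule from $\fg$ to $\fk$.
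\end{enumerate}
\end{theo}

\begin{proof}
Part (a) holds because the $X_{i,m}$ are free $A$-modules. Let $Y$ be any model, and let $y_\xi$ be the multiplicity of $L(\xi)$ in $Y|_1$. By Lemma~\ref{rigid},
\[
    \dim \Hom(L_q(\xi),Y|_q) = y_\xi.
\]
Taking $Y$ to be a good model, we see that the $L_q(\xi)$ are pairwise nonisomorphic and independent of the chosen models. For general $Y$, it follows that $\bigoplus_\xi L_q(\xi)^{\oplus y_\xi}$ embeds in $Y|_q$. Comparing dimensions, we obtain
\begin{equation} \label{decompose}
    Y|_q \cong \bigoplus_{\xi \in \Xi} L_q(\xi)^{\oplus y_\xi}.
\end{equation}
This proves (b). By Proposition~\ref{generate}, every simple classical module is a quotient of $Y|_q$ for a model $Y=S \otimes V(\lambda)$. By \eqref{decompose}, it is one of the $L_q(\xi)$. Since these are projective, every classical module is semisimple.
\end{proof}

Fix a simple $\Cl$-module $S$. Let $\Xi_S$ be the set of $\xi \in \Xi$ such that $L(\xi)$ is spinorial and $S$-isotypic over $\Cl$. For $\xi \in \Xi_S$, define
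\[
    P_q(\xi) = \Hom_{\Cl}\big( S, L_{-q}(\xi) \big).
\]
By Proposition~\ref{twist}(b), this is a barbell $\Ui_q$-module, with $B_i$ acting through $B_i'\pi_i$.

\begin{theo} \label{main}
Let $\Ui_q$ be the split iquantum group of type $A_r$ $(r \ge 2)$, $D_r$ $(r \ge 4)$, $E_6$, $E_7$, or $E_8$, where $q \in \C^\times$ is not a root of unity. Then every finite-dimensional $\Ui_q$-module is semisimple, and
\[
    L_q(\xi),\quad \xi \in \Xi, \qquad\qquad P_q(\xi)^\varepsilon,\quad \xi \in \Xi_S,\ \varepsilon \in \{\pm1\}^I,
\]
form a complete set of pairwise nonisomorphic finite-dimensional simple modules. Their dimensions are
\[
    \dim L_q(\xi) = \prod_\alpha \frac{(\xi,\alpha)}{(\rho_\fk,\alpha)}, \qquad
    \dim P_q(\xi)^\varepsilon = \frac{1}{\dim S} \prod_\alpha \frac{(\xi,\alpha)}{(\rho_\fk,\alpha)},
\]
where $\alpha$ runs over the positive roots of $\fk$.
\end{theo}

\begin{proof}
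By Proposition~\ref{families}, Theorem~\ref{classical}, and Proposition~\ref{twist}(a), it remains to treat barbell modules. By Proposition~\ref{twist}(b), tensoring with $S$ is an equivalence from barbell $\Ui_q$-modules to spinorial $\Ui_{-q}$-modules that are $S$-isotypic over $\Cl$. Its inverse is $\Hom_{\Cl}(S,-)$. The latter category is semisimple, by Theorem~\ref{classical} at $-q$.

By Theorem~\ref{classical}(a), $L_{-q}(\xi)$ is spinorial exactly when $L(\xi)$ is. In that case $\Cl$ acts on a good model of $\xi$, and each central idempotent of $\Cl$ has the same rank on the two specializations. Hence the simple objects of the category are the $L_{-q}(\xi)$ with $\xi \in \Xi_S$. The dimensions follow from Weyl's formula.
\end{proof}

\begin{rem}
In type $A$, Theorem~\ref{main} recovers the classification of \cite{IK05}. In type $E_8$, the algebra $\Cl$ is simple and $S$ is the natural module of $\fso_{16}$. The modules $S^{\otimes 3}$ and $S \otimes \fg$ contain spinorial simple $\fso_{16}$-modules of dimensions $16$, $128$, $560$, $800$, $1344$, and $1920$. Each of these gives $256$ nonclassical simple modules, of dimensions $1$, $8$, $35$, $50$, $84$, and $120$, respectively.
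\end{rem}

The assumption of finite dimension can be weakened.

\begin{cor}
A $\Ui_q$-module of arbitrary dimension on which every $B_i$ acts locally finitely is a direct sum of the modules in Theorem~\ref{main}. For any nonzero polynomials $g_i$, $i \in I$, the quotient of $\Ui_q$ by the relations $g_i(B_i)=0$ is a finite-dimensional semisimple algebra (possibly zero).
\end{cor}

\begin{proof}
By Lemma~\ref{bound}, every vector of such a module generates a finite-dimensional submodule. So the first statement follows from Theorem~\ref{main}. For the second, regard the quotient as a cyclic left module.
\end{proof}

\begin{rem} \label{BC}
Complete reducibility does not extend to all split types. In type $A_1$, the iquantum group is a polynomial ring. In type $C$, it surjects onto a polynomial ring, obtained by setting the generators at the short nodes equal to zero. It would be interesting to adapt the arguments of Sections~\ref{sec:twist}--\ref{sec:translation} to the remaining symmetric pairs.
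\end{rem}

\end{document}
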